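# Robust failure of the Kaplan–Yorke conjecture for physical measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lyapunov dimension of an ergodic measure is the threshold beyond which the dynamics contracts $\alpha$-dimensional volumes. It bounds the dimension of the measure from above. The Kaplan–Yorke conjecture asserts that this bound is attained by the physical measures of typical systems. We disprove this assertion in the $C^r$ topology, for large $r$ and in high dimension. We construct a nonempty open set of maps of $\mathbb R^d$ in which every map has an ergodic physical measure with Lyapunov dimension $d$ and information dimension below any prescribed $\varepsilon>0$. Similar open sets exist for diffeomorphisms and for vector fields. The examples have zero Lyapunov exponents and no positive ones. They come from a smooth system that simulates itself at a smaller scale and, in doing so, corrects every small perturbation.

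## I. Introduction

Consider a smooth map or flow on $\mathbb R^n$ and a compactly supported ergodic measure $\mu$, with Lyapunov exponents $\chi_1\ge\dots\ge\chi_n$. Let $X$ be the solution of the variational equation and $X^{(k)}$ its $k$ multiplicative compound. For $\alpha=k+s$, with $k$ an integer and $s\in[0,1)$, the quantity $\|X^{(k)}\|^{1-s}\|X^{(k+1)}\|^s$ grows at the rate
$$\chi_1+\dots+\chi_k+s\chi_{k+1}.\tag{1}$$
The *Lyapunov dimension* $D_L(\mu)$ is the largest $\alpha\in[0,n]$ for which (1) is nonnegative.

Contraction of $\alpha$-volumes bounds dimension. This was shown for invariant sets by Douady and Oesterlé [1] and for measures by Ledrappier [2]. Wu, Pines, Margaliot and Slotine [3] expressed the criterion through $\alpha$ compounds and used it to define $\alpha$ contracting systems. The basic question is whether this threshold is the dimension that one actually observes.

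A measure is *physical* if it gives the time averages of continuous functions for a set of initial conditions of positive volume. The Kaplan–Yorke conjecture [4], [5], in the form stated by Gröger and Hunt [6], says that for a typical system with an ergodic physical measure $\mu$, the information dimension of $\mu$ equals $D_L(\mu)$. "Typical" may mean Baire generic or prevalent.

The equality holds for SRB measures of surface diffeomorphisms [7] and for sufficiently random compositions of diffeomorphisms [8]. Related dimension formulas for generic surface repellers appear in [9]. The general conjecture is listed as unresolved in [10]. The known failures are special. They include uncoupled systems and some skew products [6], and Dirac physical measures at saddles (see [11]). Wandering domains with unusual statistics occur for dense subsets of Newhouse domains [12], [13]. None of these examples is known to survive all small perturbations.

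Here we show that the equality fails on a nonempty **open** set of maps, of diffeomorphisms, and of vector fields (Theorem 3). Such a set is neither meagre nor shy, so the conjecture fails for both meanings of "typical". For maps, the gap is almost the whole dimension of the state space. The dimension and the smoothness in our examples are large, and the measures have no positive exponent. We make no claim about the conjecture restricted to chaotic measures, or in the $C^1$ or $C^2$ topology.

The construction borrows several ideas:

- self-simulation combined with error correction, from cellular automata and tilings [14], [15];
- computation by piecewise affine maps [16];
- cancellation of an unknown error by repeating an operation in different frames, from dynamical decoupling [17];
- the deduction of rigidity from group relations, as in Weil's cohomological argument [18].

Section II sets up the tools. Section III builds the system, and Section IV shows that it is an attracting fixed point of a renormalization operator. Section V applies this to physical measures, and Section VI concludes.

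## II. Preliminaries

### A. Machines

Let $d$ be a multiple of $4$, and use the maximum norm on $\mathbb C^d$. The coordinates are called *registers*. They are grouped into pairs $\{2i-1,2i\}$ and blocks $G_i=\{4i-3,\dots,4i\}$. The partner of $k$ in its pair is $k'$. The registers in $G_1$ are *control* registers, and the others are *data* registers.

The *letters* are the identity $o$, the following maps, and their inverses. Each changes only $x_k$:
$$s_k:x_k\mapsto-x_k,\qquad a_k:x_k\mapsto2x_k,\qquad t_k:x_k\mapsto x_k+1,$$
$$e_k:x_k\mapsto x_k+x_{k'},\qquad m_k:x_k\mapsto \frac{x_k}{1-x_k}.$$
The *tests* $\rho_k^\beta$, $\beta\in\{0,1\}$, act as the identity. The domain of a letter or test is the polydisc $|x|\le20$, with two exceptions. We require $|x_k|\le2^{-9}$ for $m_k^{\pm1}$, and $|x_k-\beta|\le1/4$ for $\rho_k^\beta$. The *half domain* is the concentric polydisc with half the radii.

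Words are executed from left to right. A word is *closed* if it represents the identity. Put $M_b(x)=x/(1-bx)$. For dyadic $b=N2^{-j}$, the word $a^{-j}m^Na^j$ represents $M_b$, and $a^jt^Na^{-j}$ represents translation by $b$. On a compact set avoiding the poles of $M_{sb}$, $0\le s\le1$, we take $j$ large, so that $m^{\pm1}$ is applied only very close to $0$.

**Definition 1.** A *machine* is a finite directed graph. Its vertices are *states* and its edges are *pieces*. A piece $u$ carries a letter or test $g_u$, with domain $D_u$. From each state there leaves either one letter or the two tests of one register. A piece $u:q\to q'$ sends $(q,x)$ to $(q',g_u(x))$ for $x\in D_u$.

**Example 1.** A register with $|y|\le2$ can serve as a stack. To push a bit $\beta$, apply $y\mapsto\beta+y/16$. To pop it, test the register, subtract $\beta$ and multiply by $16$. Write $[w](y)$ for the result of pushing a binary word $w$. Popping $w$ restores $y$ exactly. Using self-delimiting codes and bottom markers, a machine can run a Turing machine on two such stacks. It can also keep the return address of a subroutine on a third. $\square$

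### B. First-order errors

We write a perturbation of a piece as $g_u+Dg_u\,\delta_u$, where $\delta_u$ is a vector field. Let $\Phi^*Z=(D\Phi)^{-1}Z\circ\Phi$. Along a path $W=u_1\dots u_N$, the *frame* $\Phi_i$ is the composition of the unperturbed maps preceding $u_i$. To first order, the perturbed composition is $W+DW\,E(W)$, where
$$E(W)=\sum_i\Phi_i^*\delta_{u_i},\qquad E(WV)=E(W)+W^*E(V).\tag{2}$$
We call $E(W)$ the *error* of $W$. An error of the form $W^*U-U$ is removed by the coordinate change $\mathrm{id}+U$.

### C. Null families

A vector field $Z$ has *own degree* at most $i$ if each $Z_k$ is a polynomial of degree at most $i$ in $x_k$. Its dependence on the other variables is unrestricted. Consider the following multisets of maps of one variable:
$$\mathcal P_6(b)=\Big\{\pm x,\ \pm\big(\tfrac3{4b}+M_b\big),\ \pm\big(-\tfrac3{4b}+M_{-b}\big)\Big\},$$
$$\mathcal P_7=\Big\{\tfrac74+M_1,\ -M_1,\ -\tfrac74+M_{-1},\ -M_{-1},\ \tfrac x2,\ -x,\ -x\Big\}.$$

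**Lemma 1.** The operator $\sum_\gamma\gamma^*$ annihilates fields of own degree at most $2$ when $\gamma$ ranges over a product of families $\mathcal P_6(b_k)$. It annihilates fields of own degree at most $1$ when $\gamma$ ranges over a product of copies of $\mathcal P_7$.

*Proof.* For the $k$th component, sum over the $k$th factor first. This reduces the claim to one variable, where $\gamma^*(x^i\partial)=(\gamma^i/\gamma')\partial$.

In $\mathcal P_6(b)$, the signs cancel the terms with $i=0,2$. For $i=1$, half the sum is
$$x+\tfrac3{4b}\big((1-bx)^2-(1+bx)^2\big)+x(1-bx)+x(1+bx)=0.$$
In $\mathcal P_7$ with $i=0$, the first four terms cancel in pairs and the rest give $2-1-1=0$. For $i=1$ the sum is $-7x+4x+3x=0$. $\blacksquare$

Since $7^{d-4}$ and $6^{d-4}$ are coprime, suitable numbers of copies of $\mathcal P_7^{\,d-4}$ and $\mathcal P_6(1)^{d-4}$ give families $\mathcal P_+$ and $\mathcal P_-$ on the data registers with
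$$|\mathcal P_+|=|\mathcal P_-|+1.\tag{3}$$
Except in Lemma 4, we precede the members of a null family by a fixed contraction $x\mapsto2^{-j}x$. This preserves Lemma 1 and makes them defined on any given bounded set.

### D. Rescaled letters

Let $p$ be a large multiple of $6$, let $H\ge10$ be an integer, and put
$$\tau=2^{-p},\qquad h=\tau^H,\qquad \nu=\tau^{1/6}.$$
Constants in $O(\cdot)$ may depend on $d$ and $H$, but not on $p$. The notation $\tilde O(\cdot)$ also allows a polynomial factor in $p$.

For each letter or test $g$, the following word $\hat g$ performs $g$ in the coordinates $x=y/\tau$.

- For a linear letter, $\hat g=g$.
- With $l=k'$,
$$\widehat{t_k^{\pm1}}=a_l^{p/3}\,(t_l^{\pm1}a_l^{-p}e_ka_l^pt_l^{\mp1})\,(a_l^{-p}e_k^{-1}a_l^p)\,a_l^{-p/3}.$$
- The word for $m_k^{\pm1}$ is $m_k^{\pm2^p}$. If $k$ is a data register, we first halve all other data registers in turn, $p/2$ times, and undo this afterwards.
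- For a test, $\hat\rho_l^\beta=a_l^p\rho_l^\beta a_l^{-p}$.

The last word brings a register to full size. To retain contraction, we will test a flattened copy of the register instead. Fix a dyadic linear combination $\varphi$ of $1$ and functions $M_b$, with $b$ small and dyadic, such that
$$|\varphi-\beta|\le\tfrac1{32},\quad|\varphi'|\le\tfrac12\qquad\text{on }|x-\beta|\le\tfrac14,\quad\beta=0,1.\tag{4}$$
It exists by Runge's theorem, because divided differences of $M_b$ in $b$ approximate every monomial $x^i$, $i\ge1$.

For $l=k'$, the map
$$S:\ x_l\mapsto\nu x_l+\varphi(x_k)$$
is represented by $a_l^{-p/6}$ followed by a fixed word. For large $p$, the word $S\rho_l^\beta S^{-1}$ performs the test $\rho_k^\beta$.

## III. A machine that executes programs

### A. Programs and routines

The *instructions* are the letters other than $o$, the tests, and two idle instructions $o_0,o_1$. The *colour* of $\rho_k^\beta$ and $o_\beta$ is $\beta$. All other instructions have colour $0$.

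A *program* is a finite directed graph whose edges carry instructions. From each vertex there leaves one edge or the two tests of one register. At most one edge of each colour enters any vertex.

A vertex $v$ has a binary code $w_v$. A fixed Turing machine, the *interpreter*, computes from $w_v$ the instruction at $v$ and the codes of its neighbours. We specify the codes in Section IV-D.

Our machine has a distinguished state $q_0$. It is *at rest at* $(v,x)$ if it is in state $q_0$ and its registers hold
$$y_1=h^2[w_v](h^2x_1),\qquad y_j=h^2x_j\ \ (j=2,3,4),\qquad y_j=\tau x_j\ \ (j>4).\tag{5}$$

A *routine* is a part of the machine that acts only on control registers. It leaves one of them, denoted $z$, untouched. It receives and returns the other three in the form (5). We need the following routines.

- $\mathrm{Next}_\beta$ and $\mathrm{Prev}_\beta$ move $v$ forward or backward along the edge of colour $\beta$. They divide $y_1$ by $h^2$, run the interpreter on stacks $1$ and $3$, empty stack $3$, and multiply $y_1$ by $h^2$. Here $z=4$.
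- $\mathrm{Fetch}$ first traverses a *delay chain* of $\tau^{-5}$ pieces labelled $o$. It then uses the interpreter in the same way to find the instruction at $v$, leaving $v$ unchanged. It has one exit per instruction, with the two tests of a register counted as one.
- $F_g$ performs a control letter or test $g$ on $x$. For the pair $\{3,4\}$, take $z=2$. The routine multiplies the pair by $\tau/h^2$, runs $\hat g$, and scales back. For a test it runs the rescaled version of $S\rho_l^\beta S^{-1}$ and has two exits. For the pair $\{1,2\}$, take $z=4$. The routine first divides $y_1$ by $h^2$ and moves $w_v$ to stack $3$, then proceeds in the same way, and finally undoes the first two steps.

Each routine $F$ has a reverse $\bar F$ that undoes it. The routines $\mathrm{Next}_\beta$ and $\mathrm{Prev}_\beta$ are reverses of each other, and so are $F_g$ and $F_{g^{-1}}$. Fetch and the test routines are their own reverses.

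### B. Protected calls

A *call of $F$ in the frame $\gamma$* has three phases.

1. Apply $\gamma$ to the data. Push a return address on $z$, and multiply $y_z$ by $h^2$.
2. Multiply the data by $h$, halving the registers in turn. Run $F$. Undo the scaling of the data.
3. Divide $y_z$ by $h^2$, pop the address, and undo $\gamma$.

All calls of $F$ use **the same pieces** in phase 2. If $F$ has several exits, the pieces after $F$ are duplicated for each exit.

A *protected call* of $F$ is a sequence of calls $F,\bar F,F,\dots,F$. The calls of $F$ use the frames in $\mathcal P_+$, and those of $\bar F$ use the frames in $\mathcal P_-$. This is possible by (3), and the net effect is that of $F$. The exit of the last call selects the continuation.

We take the contraction preceding these frames strong enough for two properties to hold on data of norm at most $6$. All steps of the call lie in half domains, and the data frames have derivative of norm at most $1$.

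From $q_0$ the machine executes a *macro*, as follows.

1. It makes a protected call of Fetch.
2. It performs a data instruction by a single piece, or a control instruction by a protected call of $F_g$. For an idle instruction it does nothing.
3. It makes a protected call of $\mathrm{Next}_\beta$, where $\beta$ is the colour of the instruction, and returns to $q_0$.

Until Section IV-E, the errors $\delta_u$ are holomorphic on their domains, with $\sup_u\|\delta_u\|_\infty\le1$.

**Lemma 2.** Let $I$ be an instruction. Suppose that its macro starts with data $|y|\le3$, lying in the half domain of $I$ if $I$ is a data instruction. Then the data components of its error are
$$Y_I(y)+O(\tau^{-5}h).\tag{6}$$
The field $Y_I=O(p)$ is holomorphic, linear in $\delta$, and independent of $v$ and $x_1,\dots,x_4$.

*Proof.* There are three kinds of steps.

Outside phase 2 there are $O(p)$ steps. Their data frames have bounded inverse derivatives. The control registers are within $O(h^2)$ of values determined by $I$ and the step. By Cauchy's estimate, substituting those values changes each term of (2) by $O(h^2)$. We put the resulting terms in $Y_I$.

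In the $O(p)$ scaling steps of phase 2, all control registers are $O(h^2)$. Replacing them by $0$ changes each term by $O(h^2/h)$. We put the resulting terms in $Y_I$ too. To bound them, fix such a piece, where the data have scale $\lambda\in[h,1]$, and expand its error at $0$. The affine part cancels over $\mathcal P_+$ or $\mathcal P_-$ by Lemma 1. The remainder contributes $O(\lambda^2/\lambda)=O(1)$.

Finally, fix one of the $O(\tau^{-5})$ steps of a routine. The control registers other than $z$ have the same values at this step in all calls of that routine within one protected call. Replace $y_z=O(h^2)$ by $0$ and expand in the data, which are $O(h)$. The affine part again cancels, and what is left contributes $O(h^2/h)$. $\blacksquare$

### C. Errors at scale $\tau$

We now work with the data in the coordinates $x=y/\tau$. A word in data letters and tests is executed by replacing each $g$ with the instructions in $\hat g$. For the moment we compute errors from the fields $Y_I$ only. The remainder in (6) is restored in Theorem 1.

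Let $\mathcal M_k$ be the class of fields that are holomorphic for $|x_k|\le3/4$, affine in the other variables, and whose $k$th component has degree at most $2$ in $x_k$.

**Lemma 3.** On bounded sets, the error of a rescaled data letter $g$ is $X_g+\tilde O(\tau^{1/3})$, where the *model error* $X_g$ is linear in $\delta$. For $g=m_k^{\pm1}$ we restrict to $|x_k|\le3/4$, and $X_g\in\mathcal M_k$. Otherwise $X_g$ is affine. Idle and control instructions also have affine model errors, with the same accuracy.

*Proof.* For a single instruction, expand $\tau^{-1}Y_I(\tau x)$ at $0$.

For $t_k^{\pm1}$, all frames are affine. Register $k'$ has a scale $\lambda\in[\tau^{5/3},\tau^{2/3}]$, and the others have scale $\tau$. The only off-diagonal entry is at most $\tau^{5/3}$. Each quadratic Taylor remainder therefore contributes
$$\tilde O\big(\max(\lambda,\tau)^2/\min(\lambda,\tau)\big)=\tilde O(\tau^{1/3}),$$
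and there are $O(p)$ steps.

For $m_k^{\pm1}$, the frames are $y_k=\tau M_s(x_k)$, with $|s|\le1$, and dilations of the other registers by factors comparable to some $\lambda\le\tau$. Discard the Taylor terms of degree at least $2$ in the other registers. In the $k$th component, also discard those of degree at least $3$ in $y_k$. What remains pulls back into $\mathcal M_k$, because Möbius maps preserve quadratic fields.

The discarded terms contribute $\tilde O(\lambda+\tau^2)$ per step. There are $2^p$ steps with $\lambda=\tau^{3/2}$ and $O(p)$ other steps. The total is $\tilde O(\tau^{1/2})$. $\blacksquare$

The model errors may be very large, so we will cancel them exactly.

## IV. Correction of errors

In Sections IV-A and IV-B, $E$ is computed by (2) from arbitrary model errors in the classes of Lemma 3. The words constructed there do not depend on $p$ or on these errors. Their errors computed from the $Y_I$ thus differ from $E$ by $\tilde O(\tau^{1/3})$.

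### A. Exact inverses

**Lemma 4.** Let $b_k$ be powers of $2$. Let $W$ be a closed word whose error has own degree at most $2$ on the polydisc $|x_k|\le4/(5b_k)$. Then there is a closed word $N(W)$ with error $-E(W)$ on the polydisc $|x_k|\le1/(64b_k)$.

*Proof.* Let $\gamma$ range over the members of $\prod_k\mathcal P_6(b_k)$ other than the identity. Each is represented by a word defined on the larger polydisc, and each maps the smaller polydisc into the larger one. Let $\bar\gamma$ be the reversed word of inverse letters. Put
$$\Omega=\prod_\gamma\gamma\bar\gamma,\qquad N(W)=\prod_\gamma\gamma W\Omega\bar\gamma.$$
The frames in $\Omega$ are coordinatewise Möbius maps, so $E(\Omega)$ has own degree at most $2$. By (2) and Lemma 1,
$$E(N(W))=E(\Omega)+\sum_\gamma\gamma^*\big(E(W)+E(\Omega)\big)=-E(W).\qquad\blacksquare$$

A *signed word* is a word in $s_k,a_k,t_k,e_k,m_k$ and their formal inverses. Each formal inverse $g^{-1}$ is executed as $N(g^{-1}g)\,g^{-1}$, whose error is exactly $-(g^{-1})^*X_g$.

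For affine $g$, Lemma 4 applies on any bounded set by taking the $b_j$ small. For $g=m_k$ we take $b_k=2$. Then $m_k^{-1}m_k$ keeps $|x_k|\le2/3$ on the larger polydisc. We therefore require the input and output of each $m_k^{\pm1}$ in a signed word to satisfy $|x_k|\le2^{-7}$.

For a signed word $\gamma$ and a closed word $W$, we now have
$$E(\gamma W\gamma^{-1})=\gamma^*E(W).\tag{7}$$

### B. Rigidity of the letters

**Proposition 1.** There is an affine field $U$, linear in the model errors of the $a_k$ and $t_k$, with the following property. Every data letter $g$ is represented on its domain by a signed word with error $g^*U-U$.

*Proof.* For a field $Z$ depending linearly on the model errors, write $Z\equiv0$ if on every polydisc $Z$ is the error of a closed signed word. These fields form a group. By (7), the group is invariant under pullback by affine letters. Two words in affine letters that represent the same map have congruent errors.

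If $E(g)\equiv Z$, then prefixing a closed word gives a word for $g$ with error $Z$, on any given bounded set. We use that word in place of $g$, and its formal inverse in place of $g^{-1}$. We may also subtract $g^*U-U$ from the errors of all letters, with $U$ affine. This preserves the classes in Lemma 3 and the errors of closed words. We must reduce all errors to zero by these two operations.

We use two facts.

**(F1)** Suppose that a diagonal map $A$ acts on a space of fields diagonalizably, with eigenvalues in $\{\frac12,1,2\}$. Then
$$\pi_A=-2\big((A^*)^{-1}-1\big)(A^*-1)$$
is the projection onto the eigenspaces for $\frac12$ and $2$. Hence $(A^*-1)Z\equiv0$ implies $\pi_AZ\equiv0$. Write $\pi_l$ for $\pi_{a_l}$.

**(F2)** If $\xi$ is independent of $x_l$ and $\xi\partial_l\equiv0$, then $c\,\xi x_l^i\partial_l\equiv0$ for all dyadic $c$ and $i=0,1,2$. Indeed, apply (7) and
$$(M_{-b}^*-M_b^*)\partial=4bx\partial,\qquad(M_b^*+M_{-b}^*-2)\partial=2b^2x^2\partial,\qquad(t^*-1)x\partial=\partial,$$
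with $b$ a small power of $2$. This loses at most $2$ in the radius of validity.

*Step 1: dilations.* The operator $\prod_l(1-\pi_l)$ projects affine fields onto diagonal linear fields. It has the form $\sum c_\gamma\gamma^*$, where the $\gamma$ are products of dilations and the $c_\gamma$ are integers with sum $1$. Since $a_k$ commutes with $\gamma$,
$$E(a_k)\equiv\gamma^*E(a_k)-(a_k^*-1)E(\gamma).$$
Sum with weights $c_\gamma$ and take $U=-\sum c_\gamma E(\gamma)$. We may then assume that $E(a_k)=\sum_j\Delta_{kj}x_j\partial_j$ for all $k$.

*Step 2: translations.* Let $X=E(t_k)$. For $l\ne k$, the relation $t_ka_l=a_lt_k$ gives
$$(a_l^*-1)X\equiv\Delta_{lk}\partial_k.$$
Applying $(a_l^*)^{-1}-1$ shows that $\pi_lX\equiv0$. So we may assume $X=\xi\partial_k+Z$, with $Z=\sum_j\zeta_jx_j\partial_j$. The same relation then gives $\Delta_{lk}\partial_k\equiv0$.

The relation $t_ka_k=a_kt_kt_k$ gives
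$$-Z+(\Delta_{kk}-\zeta_k/2)\partial_k\equiv0.$$
Applying $1-\pi_k$ yields $Z\equiv0$. After removing $Z$, the relation yields $\Delta_{kk}\partial_k\equiv0$. By (F2), all $E(a_l)\equiv0$. Finally, the coordinate change with field $\xi x_k\partial_k$ removes $\xi\partial_k$ and does not affect the other translations or the dilations. All $a_k$ and $t_k$ now have zero error.

*Step 3: reflections and shears.* Let $g$ be $s_k$ or $e_k$, with error $X$. Since $g$ commutes with each $a_ja_{j'}$, (F1) reduces $X$ to a sum of terms $X_{jl}x_l\partial_j$ with $l\in\{j,j'\}$.

The word $t_lg$ equals $g$ followed by an integer translation. Hence $(t_l^*-1)X=\sum_jX_{jl}\partial_j\equiv0$. Applying $\pi_j$ and (F2) gives $X_{jl}x_j\partial_j\equiv0$. Since $(e_j^*-1)x_j\partial_j=x_{j'}\partial_j$, we get $X\equiv0$.

*Step 4: the nonlinear letter.* Restrict the polydiscs to $|x_k|\le2^{-8}$. The letter $m_k$ commutes with $a_l$ for $l\ne k$. So (F1) reduces its error to
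$$Q(x_k)\partial_k+\sum_{l\ne k}f_l(x_k)x_l\partial_l,\qquad Q(x)=\xi_0+\xi_1x+\xi_2x^2.$$
Commutation with $t_l$ gives $f_l\partial_l\equiv0$, and (F2) removes the sum. We now drop the index $k$.

Suppose that $(r_0+r_1x+r_2x^2)\partial$ is the error of a closed word defined only for $x$ near $0$, the other registers being in any given bounded set. We claim that every $r_i\partial\equiv0$. Conjugation by a power of $a^{-1}$ makes the word valid on an arbitrarily large disc and multiplies the coefficients by powers of $2$. The operator $(t^*-1)^2$ isolates the top coefficient, and (F2) removes its term. Repeat with the lower coefficients. The total loss of radius is bounded, which proves the claim.

The relation $am=mma$ gives the field $(a^*-1-m^*)Q\partial$. Its linear and quadratic coefficients are $2\xi_0-\xi_1$ and $\xi_1-\xi_0$. So we can remove $\xi_0$ and $\xi_1$. The word for $M_b$ then has error $b\xi_2x^2\partial$.

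Now apply, in this order,
$$x+1,\qquad M_{-1},\qquad x-\tfrac12,\qquad4x,\qquad M_{1/2}.$$
The composition is the identity near $0$. Its error has constant coefficient $-\xi_2$, so $\xi_2$ can be removed too.

The formal inverse of the resulting word represents $m_k^{-1}$ on $|x_k|\le2^{-9}$. This completes the proof. $\blacksquare$

### C. Tests and control letters

**Lemma 5.** Every test and every control letter is represented on its domain by a word whose data error, computed from the $Y_I$, is $\tilde O(\tau^{1/6})$. The words for $\rho_k^0$ and $\rho_k^1$ differ only in the outcomes attached to their tests.

*Proof.* For a control letter $g$, alternate the instructions $g$ and $g^{-1}$. Conjugate them by signed words for the members of $\mathcal P_+$ and $\mathcal P_-$, respectively. The affine model errors cancel by (7) and Lemma 1. For a control test, use the test in both roles.

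Now consider a data test $\rho_k^\beta$, and let $l=k'$. Let $Z$ be the error of $\hat\rho_l^\beta$ on $|x_l-\beta|\le1/16$. Its frames multiply $x_l$ by $2^{-i}$, $0\le i\le p$, and the other registers by $\tau$. Cauchy's estimate gives $\partial_l^2Z_l=\tilde O(1)$. It also shows that, for $j\ne l$, $Z_j$ is within $\tilde O(\tau)$ of a function affine in $x_j$.

Form the product $W_1$ of the signed conjugates of $\rho_l^\beta$ by a product of families $\mathcal P_6(1)$ on the data registers other than $l$. By Lemma 1, its error is
$$Z'\partial_l+\tilde O(\tau^{1/3}),\qquad\text{with }\ \partial_l^2Z'=\tilde O(1).$$

Put $W_2=SW_1S^{-1}$, with $S$ signed. The word $S$ has $O(p)$ letters, and its frames have inverse derivatives $O(1/\nu)$. So the error of $W_2$ is
$$\nu^{-1}(Z'\circ S)\,\partial_l+\tilde O(\tau^{1/3}/\nu).$$
The second derivative of the first term in $x_l$ is $\tilde O(\nu)$. A final product of signed conjugates of $W_2$, by $\mathcal P_6(1)$ on register $l$, therefore has error $\tilde O(\nu+\tau^{1/3}/\nu)=\tilde O(\tau^{1/6})$. $\blacksquare$

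### D. Self-simulation

**Theorem 1.** Fix $H\ge10$. For every sufficiently large $d\in4\mathbb N$, and then for large $p$, there is a machine with invertible affine maps $\Lambda_q$ and paths $\sigma(u)$ such that the following hold.

(a) Let $u:q\to q'$ be a piece and $x\in D_u$. From $(q_0,\Lambda_qx)$ the machine follows $\sigma(u)$, within the half domains, and arrives at $(q_0,\Lambda_{q'}g_u(x))$.

(b) The frames along $\sigma(u)$, as functions of $x$, have derivative of norm at most $3/4$. In the delay chain the norm is at most $h$.

(c) The path $\sigma(u)$ consists of between $1$ and $\tau^{-2}$ copies of the delay chain and at most $\tau^{-2}$ other pieces.

(d) Let $B=\{|x|\le1\}$. There is a state $*$ from which a *boot path* leads to $q_0$ and takes $B$ into $\Lambda_*(\frac12B)$, within the half domains.

(e) Let $E_u$ be the error of $\sigma(u)$ in the coordinate $x$. There is an affine field $U(\delta)$, depending linearly on the $1$-jets of $\delta$ at finitely many real points and real for real $\delta$, such that
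$$(L\delta)_u=E_u+U-g_u^*U$$
satisfies $\|L^{d/4}\|<1$ in the supremum norm on holomorphic errors.

*Proof.* *The program.* Let $\Pi$ move the contents of each block $G_i$ to $G_{i+1}$, cyclically. The program has a vertex for each state $q$ of the machine. Define $\Lambda_qx$ to be the rest position (5) at $(q,\Pi x)$.

For each state $q'$, add a binary tree of depth at least one, directed towards $q'$, with one leaf for each piece entering $q'$. Label its edges $o_0,o_1$, giving different labels to edges that enter the same vertex.

For a piece $u:q\to q'$, let $V_u$ be the word from its leaf to $q'$. Join $q$ to this leaf by the word of Proposition 1 or Lemma 5 for $\Pi\circ g_u\circ\Pi^{-1}$, followed by $N(V_u)$. If $g_u=o$, only $N(V_u)$ is used. The paths for two tests leaving $q$ share their initial segment, up to the first test instruction. Let $\sigma(u)$ be the path followed by the machine while it executes the instructions from $q$ to $q'$.

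*The codes.* Apart from the boot path, the program is a fixed finite graph whose edges are replaced by words. These words are built by concatenation and by powers with exponents $cp$ ($c$ rational), $2^p$ or $2^{5p}$, nested at most three deep. Let $T$ be a finite table containing this description, the numbers $d,H$, and the word assigned to each letter. It does not depend on $p$.

The code $w_v$ lists $T$, $p$ and the position of $v$. The position consists of a bounded amount of data and at most three counters of at most $5p+1$ bits each.

The boot path multiplies all registers by $h^2/4$, pushes $w_*$ on register $1$, multiplies $y_1$ by $h^2$, and enters $q_0$ by a piece $o$. Only this last piece is recorded in $T$. The rest of the boot path, and the part of the program that simulates it, can be computed from $(T,p)$.

Consequently, a single interpreter works for all tables. For $p\ge p_0(T)$ it takes time polynomial in $p$ and uses at most $C_0p$ stack bits, where $C_0$ is an **absolute** constant. The choices are made in this order: the interpreter, $H$, $d$, the table $T$, and $p$. The definition is therefore not circular.

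*Properties (a)–(d).* Property (d) follows from (5).

The words of this section keep the rescaled data bounded independently of $p$. For large $p$, the actual data between macros thus satisfy $|y|\le2$. At an instruction $m_k^{\pm1}$ we have $y_k=O(\tau)$, and at a test we have $|y_l-\beta|\le1/16$. The same holds inside the routines $F_g$. With Example 1 and the choice of frames in Section III-B, this proves (a).

Outside a rescaled test, the frames have derivative $O(\tau^{2/3})$. Inside one, the bound is $\frac12+O(\nu)$, by (4). In the delay chain the data carry a further factor $h$, and the control registers carry a factor at most $h^2$. This proves (b).

Each piece is simulated by $\tilde O(2^p)$ instructions, of which $O(1)$ are control instructions. A macro contains $O(1)$ delay chains. It has $\tilde O(2^p)$ other steps for a control instruction, and $\tilde O(1)$ otherwise. This proves (c).

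*Property (e).* Take $U$ from Proposition 1, transported by $\Pi$. Its dependence on $\delta$ is as stated, by the construction of $Y_I$ and $X_g$.

Between macros, the data frames have inverse derivatives $O(\tau^{-5/3}/\nu)=O(\tau^{-2})$. The remainders in (6) thus contribute $O(\tau^{-2}\tau^{-2}\tau^{-5}h)=O(\tau)$. By Proposition 1 and Lemmas 4 and 5, the components of $L\delta$ stored in data registers are $\tilde O(\tau^{1/6})$. For large $p$ they are at most $\tau^{1/7}$.

For the components stored in the control block we use no cancellation. There are at most $2\tau^{-7}$ steps, with inverse derivatives $O(h^{-4}16^{C_0p})$. For large $p$ these components are at most $\tau^{-A}$, where $A=4H+4C_0+9$. The exponent $A$ does not depend on $d$.

All letters act block by block, so (2) does not mix components belonging to different blocks. We arrange the same for $U$. Split $\delta$ according to the block of its components, apply $U$ to each part, and retain only the components in the corresponding block. The estimate for each part is unchanged. Writing $\delta^{(i)}$ for the components in $G_i$, we obtain
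$$\|(L\delta)^{(i)}\|\le\tau^{1/7}\|\delta^{(i+1)}\|\quad(i<d/4),\qquad\|(L\delta)^{(d/4)}\|\le\tau^{-A}\|\delta^{(1)}\|.$$
In $d/4$ iterations each block serves once as the control block. Hence
$$\|L^{d/4}\|\le\tau^{(d/4-1)/7-A},$$
which is less than $1$ once $d>28A+4$. $\blacksquare$

### E. Stability of the renormalization

Fix the machine of Theorem 1. From now on constants may depend on $p$, and $D_u$ and $B$ denote real boxes. Let $\|\cdot\|_r$ be the $C^r$ norm on these boxes.

For small $\delta$, put $\psi_q=\Lambda_q\circ(\mathrm{id}+U(\delta))$. Define $R\delta$ by
$$g_u+Dg_u\,(R\delta)_u=\psi_{q'}^{-1}\circ\big(\text{perturbed composition along }\sigma(u)\big)\circ\psi_q.\tag{8}$$
By (a), this is well defined and $R0=0$.

**Theorem 2.** For large $r$, the origin is an asymptotically stable fixed point of $R$ in $C^r$.

*Proof.* For small $\delta$, the perturbed frames have derivative of norm at most $7/8$. Let $\Delta_i$ be the difference between the $i$th perturbed and unperturbed frames. For $r\ge2$, the chain rule gives $\|\Delta_i\|_{r-1}\le C_r\|\delta\|_{r-1}$ and
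$$\|D^r\Delta_{i+1}\|_0\le C\|D^r\Delta_i\|_0+C(7/8)^r\|\delta\|_r+C_r\|\delta\|_{r-1},$$
where $C$ does not depend on $r$. The paths have fixed lengths, so
$$\|R\delta\|_r,\ \|L\delta\|_r\le C'(7/8)^r\|\delta\|_r+C_r\|\delta\|_{r-1},\tag{9}$$
with $C'$ independent of $r$. Taylor's formula for compositions, which costs one derivative, gives
$$\|R\delta-L\delta\|_{r-1}\le C_r\|\delta\|_r^2.\tag{10}$$
Choose $r\ge3$ with $C'(7/8)^{r-1}\le1/4$.

We use Hennion's theorem [19]. If $\|L^n\delta\|\le\kappa^n\|\delta\|+C_n|\delta|_w$ for all $n$, and the unit ball is totally bounded in the weaker norm $|\cdot|_w$, then the essential spectral radius of $L$ is at most $\kappa$. By (9), this applies on $C^{r-1}$, with the weak norm $C^{r-2}$ and $\kappa=1/4$.

Interpolation in (9) also gives $\|L\delta\|_{r-1}\le\frac12\|\delta\|_{r-1}+C_r\|\delta\|_0$. For polynomial $\delta$, property (e) gives $L^n\delta\to0$ in $C^0$, and therefore in $C^{r-1}$. The finite-rank spectral projection for the eigenvalues of modulus at least $1$ thus vanishes on a dense set, so it is zero. Hence there is an equivalent norm $|\cdot|$ on $C^{r-1}$ with $|L\delta|\le\theta|\delta|$ and $\theta<1$.

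Put $V(\delta)=|\delta|+\eta\|\delta\|_r$. By (9) and (10),
$$V(R\delta)\le(\theta+C_r\eta)|\delta|+\big(\eta/4+C_r\|\delta\|_r\big)\|\delta\|_r.$$
Take $\eta$ small. Then $V(R\delta)\le\theta'V(\delta)$ near the origin, with $\theta'<1$. $\blacksquare$

## V. An application: physical measures

Let
$$\overline{\dim}\,\mu=\operatorname*{ess\,sup}_x\ \limsup_{\varrho\to0}\frac{\log\mu(B(x,\varrho))}{\log\varrho}.$$
This bounds the Hausdorff dimension and the upper information dimension of $\mu$ from above (for the latter, see [6, Sec. 2]).

**Theorem 3.** Let $\varepsilon>0$. For every sufficiently large $d\in4\mathbb N$ there are $r<\infty$ and nonempty $C^r$-open sets, containing $C^\infty$ systems, of

1. maps of $\mathbb R^d$,
2. diffeomorphisms of $\mathbb R^{d+1}$,
3. vector fields on $\mathbb R^{d+2}$,

with the following property. Every system in these sets has a compact, uniquely ergodic invariant set $K$ that is the $\omega$-limit set of every point of a nonempty open set. Its invariant measure $\mu$ is physical. In cases 1 and 2,
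$$\overline{\dim}\,\mu<\varepsilon,\qquad D_L(\mu)=d.$$
In case 3,
$$\overline{\dim}\,\mu<1+\varepsilon,\qquad D_L(\mu)=d+1.$$

*Proof.* Take $H\ge10$ with $20/H<\varepsilon$. Identify the states of the machine with disjoint translates of $[-100,100]^d$. The pieces become maps on disjoint boxes. Extend them, by the same formulas near these boxes, to a smooth map of $\mathbb R^d$. Let $f$ be any sufficiently $C^r$-close map.

By Theorem 2, all its renormalizations $f_n$ are defined and remain close to the machine. Let $\Psi_n$ be the composition of the first $n$ charts in (8). It is affine on each cube.

Put $\ell_n(u)=|\sigma^n(u)|$. An *$n$-segment of type $u$* is an orbit segment of $f$ of length $\ell_n(u)$ that starts in $\Psi_n(D_u)$. By (8), an $(n+1)$-segment of type $u$ is a concatenation of $n$-segments whose types spell $\sigma(u)$.

The sets $f^i\Psi_n(D_u)$, $0\le i<\ell_n(u)$, are the *$n$-cells*. Each is the image of $D_u$ under a composition of $n$ perturbed frames, so its diameter is at most $40(7/8)^n$.

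By (d), applied to each $f_n$, an orbit starting in the box $B$ of state $*$ passes successively through $\Psi_1(B),\Psi_2(B),\dots$. For every $n$, it is eventually a concatenation of $n$-segments. All these orbits have the same itinerary, so they are asymptotic and have the same $\omega$-limit set $K$. By compactness, every orbit in $K$ is also a concatenation of $n$-segments, after an initial partial segment.

*Step 1: lengths.* Let $\ell_n^+$ and $\ell_n^-$ be the largest and smallest values of $\ell_n$. Let $\lambda_n$ be its sum over the delay chain. By (c),
$$\ell_{n+1}^-\ge\lambda_n\ge\tau^{-5}\ell_n^-,\qquad\ell_{n+1}^+\le\tau^{-2}(\lambda_n+\ell_n^+).$$
Induction gives $\ell_n^+\le2\tau^{-2}\ell_n^-\le\lambda_n$. Within an $(n+1)$-segment, the $n$-segments whose type is outside the delay chain thus occupy a fraction of time at most
$$\tau^{-2}\ell_n^+/\lambda_n\le2\tau\le1/16.\tag{11}$$

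*Step 2: time averages.* Fix a Lipschitz function, and let $A_n(u)$ be its average over one $n$-segment of type $u$. Another choice of segment changes this by $O((7/8)^n)$.

Up to the same error, $A_{n+1}(u)$ is a convex combination of the $A_n(u')$. By Step 1, the first piece of the delay chain has weight at least some $c>0$, independent of $n$ and $u$. So the oscillation of $A_n$ contracts by the factor $1-c$, and the intervals spanned by its values are nested, both up to summable errors. All $A_n(u)$ therefore tend to one limit.

Time averages converge to this limit on $B$ and on $K$. Hence $K$ is uniquely ergodic, and its measure $\mu$ is physical.

*Step 3: exponents.* The derivative along an $n$-segment has the form $D\Psi_n\,Df_n\,(D\Psi_n)^{-1}$. This matrix and its inverse have norm at most $C^{n+1}$, while the segment has length at least $\tau^{-5n}$. Thus
$$|\chi_i|\le(n+1)\tau^{5n}\log C\quad\text{for every }n.$$
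All exponents vanish, and $D_L(\mu)=d$.

*Step 4: dimension.* Call an $n$-cell *good* if at least $n/2$ of its $n$ frames belong to the delay chain. By (b), a good cell has diameter at most $\varrho_n=40(2h)^{n/2}$.

Apply (11) at each of the $n$ successive subdivisions of an $n$-segment. The cells that are not good occupy a fraction of time at most $2^n16^{-n/2}=2^{-n}$. The union of the good cells is closed, so its measure is at least $1-2^{-n}$.

There are $O(\tau^{-8n})$ cells. Those of measure less than $\tau^{9n}$ have total measure $O(\tau^n)$. By the Borel–Cantelli lemma, for almost every $x$ and all large $n$,
$$\mu(B(x,2\varrho_n))\ge\tau^{9n}.$$
Since $\varrho_n$ is geometric,
$$\overline{\dim}\,\mu\le\frac{18p}{Hp-1}\le\frac{20}H<\varepsilon.$$
This proves case 1.

*Step 5: diffeomorphisms.* Add a coordinate $w\in[-1,1]$ and choose distinct numbers $c_u\in(-1,1)$. Over a neighbourhood of the box of $u$, put $F_0(x,w)=(g_u(x),c_u)$. Let $F=(F^1,F^2)$ be $C^{r+2}$-close to $F_0$. We reduce $F$ to case 1 by the usual construction of a strong stable foliation.

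Let $\omega(x)$ be a cutoff supported in these neighbourhoods and equal to $1$ near the boxes. On functions $v:\mathbb R^d\times[-1,1]\to\mathbb R^d$, consider the operator
$$v\mapsto\omega\,(F^1_x)^{-1}\big[(F^2_xv+F^2_w)\,v\circ F-F^1_w\big].$$
The coefficients $F^2_x,F^2_w,F^1_w$ are $C^{r+1}$-small. The operator therefore maps the unit ball of $C^{r+1}$ into a small ball, and it is a $C^0$ contraction there. Its iterates converge to a $C^r$-small fixed point $v$. Near the boxes, $DF$ preserves the line field spanned by $(v,1)$.

Let $P$ be the projection to $w=0$ along its integral curves. In the coordinates $(P,w)$ we have
$$F(x,w)=(f(x),G(x,w)),\qquad f=P\circ F(\cdot,0).$$
Here $f$ is $C^r$-close to the machine, so Steps 1–4 apply to it. On each box, $G$ has an arbitrarily small Lipschitz constant $\kappa$, and $f$ has an inverse with a fixed Lipschitz constant $C$.

Take two orbits lying over segments of the same type, and let $d_i$ be their base distance at time $i$. If $C\kappa\le1/2$, their distance in $w$ is at most
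$$2\kappa^i+\sum_{j=1}^i\kappa^jd_{i-j}\le2\kappa^i+d_i.$$
So Step 2 applies to $F$, with an additional summable error $O(1/\ell_n^-)$. Step 4 applies after discarding the first $n^2$ times of each $n$-segment. The derivative is triangular, with $d$ zero exponents and one negative exponent. Thus $D_L=d$.

It remains to find a diffeomorphism close to $F_0$ on these boxes. For small $\eta>0$ and suitable signs, the maps $(x,w)\mapsto(g_u(x),c_u\pm\eta w)$ are orientation-preserving embeddings with disjoint images. By the disc theorem [20], such embeddings of finitely many disjoint balls extend to a compactly supported diffeomorphism, isotopic to the identity. This proves case 2.

*Step 6: vector fields.* That diffeomorphism is the period map of a periodic vector field on a large ball. Embed the product of this ball with the time circle in $\mathbb R^{d+2}$. Every nearby autonomous vector field has a return map covered by Step 5. Suspending $K$ and $\mu$ preserves unique ergodicity and the open basin. It adds one to the local dimension and adds one zero exponent. This proves case 3. $\blacksquare$

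**Corollary 1.** For every $\varepsilon>0$ and some $n$, there is an open set of vector fields on $\mathbb R^n$, containing polynomial fields, with the following property. Each has a physical measure of dimension less than $1+\varepsilon$, yet it is not $\alpha$ contracting on the support of that measure, in any metric, for any $\alpha\le n-1$.

*Proof.* Take $n=d+2$. The open set in Theorem 3 is defined by $C^r$-closeness on a compact set, so it contains polynomial fields. By [3, Sec. IV], $\alpha$ contraction on a compact invariant set, with or without a scaling matrix, makes $\|X^{(k)}\|^{1-s}\|X^{(k+1)}\|^s$ decay exponentially. Then (1) is negative. For our measures, (1) is zero for all $\alpha\le d+1$. $\blacksquare$

**Remark 1.** The sets in Theorem 3 are also open and nonempty in $C^{r'}$ for every $r\le r'\le\infty$. The construction is local, so it can be placed in any manifold of the stated dimension.

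**Remark 2.** The set $K$ is an attractor in Milnor's sense, and every orbit converging to $K$ has the statistics of $\mu$. We do not claim that $K$ attracts a whole neighbourhood of itself.

## VI. Conclusion

Contraction of $\alpha$-volumes gives an upper bound on dimension. We showed that, for physical measures, this bound can be far from sharp throughout an open set of smooth systems. In high dimension and high smoothness, a valid Kaplan–Yorke formula therefore needs a dynamical hypothesis in addition to typicality. Natural candidates are a positive exponent or the SRB property.

We made no attempt to minimize $d$ or $r$. It would be interesting to determine their least possible values, and whether $K$ can be made asymptotically stable.

## References

[1] A. Douady and J. Oesterlé, "Dimension de Hausdorff des attracteurs," *C. R. Acad. Sci. Paris*, vol. 290, 1980.

[2] F. Ledrappier, "Some relations between dimension and Lyapounov exponents," *Comm. Math. Phys.*, vol. 81, 1981.

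[3] C. Wu, R. Pines, M. Margaliot, and J.-J. Slotine, "Generalization of the multiplicative and additive compounds of square matrices and contraction in the Hausdorff dimension," arXiv:2012.13441.

[4] J. L. Kaplan and J. A. Yorke, "Chaotic behavior of multidimensional difference equations," *Lecture Notes in Math.*, vol. 730, 1979.

[5] P. Frederickson, J. L. Kaplan, E. D. Yorke, and J. A. Yorke, "The Liapunov dimension of strange attractors," *J. Differential Equations*, vol. 49, 1983.

[6] M. Gröger and B. R. Hunt, "Coupled skinny baker's maps and the Kaplan–Yorke conjecture," arXiv:1303.0030.

[7] L.-S. Young, "Dimension, entropy and Lyapunov exponents," *Ergodic Theory Dynam. Systems*, vol. 2, 1982.

[8] F. Ledrappier and L.-S. Young, "Dimension formula for random transformations," *Comm. Math. Phys.*, vol. 117, 1988.

[9] J. Li, W. Pan, Y. Tong, and D. Xu, "Dimensions of surface repellers and attractors of non-linear planar IFSs," arXiv:2608.30744.

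[10] "A formula for determining where chaotic trajectories rarely visit: theory and examples," arXiv:2612.47162, Sec. 13.

[11] P. Guarino, P.-A. Guihéneuf, and B. Santiago, "Dirac physical measures on saddle-type fixed points," arXiv:1909.02172.

[12] S. Kiriki and T. Soma, "Takens' last problem and existence of non-trivial wandering domains," *Adv. Math.*, vol. 306, 2017.

[13] P. Berger, "Emergence in dynamical systems," arXiv:2609.28264.

[14] P. Gács, "Reliable cellular automata with self-organization," arXiv:math/0003117.

[15] B. Durand, A. Romashchenko, and A. Shen, "Fixed-point tile sets and their applications," arXiv:0910.2415.

[16] C. Moore, "Generalized shifts: unpredictability and undecidability in dynamical systems," *Nonlinearity*, vol. 4, 1991.

[17] L. Viola, E. Knill, and S. Lloyd, "Dynamical decoupling of open quantum systems," *Phys. Rev. Lett.*, vol. 82, 1999.

[18] A. Weil, "Remarks on the cohomology of groups," *Ann. of Math.*, vol. 80, 1964.

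[19] H. Hennion, "Sur un théorème spectral et son application aux noyaux lipchitziens," *Proc. Amer. Math. Soc.*, vol. 118, 1993.

[20] R. S. Palais, "Extending diffeomorphisms," *Proc. Amer. Math. Soc.*, vol. 11, 1960.
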